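# Low-degree unitaries are juntas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantum Nisan–Szegedy theorem: a unitary of Pauli degree $d$ acts nontrivially on at most $2^{O(d^2)}$ qubits. In particular, the $\ell_1$ norm of its Pauli coefficients is bounded in terms of $d$ alone, which answers a question of Arunachalam, Dutt, Escudero Gutiérrez and Palazuelos. This also proves the qualitative form of a 2008 conjecture of Montanaro and Osborne. We obtain their conjectured rate $2^{O(d)}$ for block-multilinear unitaries, but not in general. The main tool is an operator-valued version of Pouzet's theorem that zero divisors in the set algebra have small transversals.

## 1. Introduction

Every operator $A\in\mathcal M_n=M_2(\mathbb C)^{\otimes n}$ has a unique expansion $A=\sum_P\widehat A(P)P$ in Pauli strings $P\in\{I,X,Y,Z\}^{\otimes n}$. Let $\operatorname{supp}P$ be the set of non-identity positions of $P$, and let $|P|$ be its size. A *term* of $A$ is a string $P$ with $\widehat A(P)\ne0$. The *degree* of $A$ is the largest value of $|P|$ over its terms.

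The union $\operatorname{supp}A$ of the supports of the terms is the set of qubits on which $A$ acts nontrivially. We call $A$ a *$K$-junta* if $|\operatorname{supp}A|\le K$. A *quantum Boolean function* is a Hermitian unitary.

### The problems

Nisan and Szegedy [NS] proved that a Boolean function of degree $d$ depends on at most $d2^{d-1}$ variables. Chiarelli, Hatami and Saks [CHS] improved this to $O(2^d)$. Two quantum analogues have been proposed.

**Conjecture** (Montanaro and Osborne [MO, §12, Conjecture 4]). A quantum Boolean function that acts nontrivially on $n$ qubits has degree $\Omega(\log n)$.

**Question** (Arunachalam, Dutt, Escudero Gutiérrez and Palazuelos [ADEP, §1.3]). Is there a constant $C(d)$ such that $\sum_P|\widehat U(P)|\le C(d)$ for every unitary $U$ of degree $d$, on any number of qubits?

The classical proof uses the fact that every relevant variable has influence at least $2^{-d}$. This fails for quantum Boolean functions. For example, the second qubit of $\cos\theta\,X\otimes I+\sin\theta\,Z\otimes Z$ can have arbitrarily small positive influence.

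### Previous results

Quantum Boolean functions of degree one are $1$-juntas [MO]; see also [BGX]. To my knowledge, for $d\ge2$ no bound independent of $n$ was known for either $|\operatorname{supp}U|$ or $\sum_P|\widehat U(P)|$. The closest results are the following.

* The noncommutative Bohnenblust–Hille inequality [HCP, VZ] bounds the $\ell_{2d/(d+1)}$ norm of the coefficients in terms of $d$.
* That inequality, and the quantum Friedgut theorem of [RWZ], give *approximation* by juntas whose size grows as the error tends to zero. They apply to all contractions, including $\frac1n\sum_iZ_i$, so they cannot give an exact junta theorem.
* The quantum KKL theorem of Jiao, Lin, Luo and Zhou [JLLZ] finds an influential qubit. It does not bound the number of qubits with small positive influence.

In the other direction, there are quantum Boolean functions of degree $d$ that act on $(3^d-1)/2$ qubits [JKMN]. There are also ones with $\ell_1$ norm $2^{\Omega(d^2)}$; see [SVZ, §4] and Section 5 below.

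### New results

**Theorem 1.** Let $U$ be a unitary of degree at most $d$, where $d\ge1$. Then

$$|\operatorname{supp}U|\le 2^{19d(d+1)}\qquad\text{and}\qquad \sum_P|\widehat U(P)|\le 2^{20d^3}.$$

This answers the Question affirmatively. As pointed out in [ADEP, §1.3], an affirmative answer improves the dependence on $\varepsilon$ in their algorithm for learning degree-$d$ unitaries to $1/\varepsilon^2$.

For the Conjecture, Theorem 1 gives degree $\Omega(\sqrt{\log n})$. **The rate $\Omega(\log n)$ is not proved here in general.** Corollary 9 proves it for block-multilinear unitaries.

Theorem 1 follows from a more precise statement. For a set $T$ of qubits, let $\deg_TA$ be the largest value of $|T\cap\operatorname{supp}P|$ over the terms $P$ of $A$.

**Theorem 2.** Let $1\le m\le d$. Suppose that $A$ has degree at most $d$ and that $\deg_TA\le m$.

(a) If $A$ is Hermitian and has at most $s$ distinct eigenvalues, where $s\ge2$, then $|T\cap\operatorname{supp}A|\le2^{19(s-1)^2md}$.

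(b) If $A$ is unitary, then $|T\cap\operatorname{supp}A|\le2^{19m(d+1)}$.

The equation $A^2=I$ alone is not enough. The non-Hermitian operator $Z_0+(X_0+\mathrm iY_0)\sum_{j=1}^nZ_j$ has degree two and squares to $I$.

### Method and credit

To prove Cameron's conjecture on orbit algebras, Pouzet [Po] studied the set algebra $\mathbb K[x_i]/(x_i^2)$ in characteristic zero. He showed that if two nonzero homogeneous elements have product zero, then their supports have a common transversal whose size is bounded in terms of the degrees. This is the idea we use. It suits our problem because it does not depend on the sizes of the coefficients.

The top-degree parts of Pauli expansions multiply as in the set algebra. So $H^2=I$ forces the top-degree part of $H$ to square to zero. We remove a transversal, which lowers the degree, and repeat. Repeatedly hitting the top-degree monomials is an idea of Nisan and Smolensky (see [BdW]).

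A removed qubit cannot be fixed to a value, as a classical variable can. It stays in the coefficients. We therefore need Pouzet's principle for *operator* coefficients, with a bound independent of their dimension. This is Theorem 3.

Pouzet's proof uses Ramsey's theorem and a finite colouring of the scalars that rules out cancellation. We replace these by a rescaling in the style of Kempf and Ness [KN] and an estimate of high Gaussian moments. That estimate uses product-state symbols, as in [Li, VZ]. It also uses the Maurey–Pisier rotation argument, in the form used by Eskenazis and Ivanisvili [EI].

## 2. Standard tools

For $A\in\mathcal M_\ell$ write $\|A\|_q=(2^{-\ell}\operatorname{Tr}|A|^q)^{1/q}$, so that $\|A\|_2^2=\sum_P|\widehat A(P)|^2$. For a real function $u$ on Euclidean space, $\|u\|_{L^q}$ denotes its norm with respect to the standard Gaussian measure. We use four published facts.

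**(F1) Quantum hypercontractivity** [MO, Corollary 51]. If $A$ is Hermitian of degree at most $k$, then $\|A\|_4\le3^{k/2}\|A\|_2$. By Hölder's inequality, two such operators satisfy $\|AB\|_2\le3^k\|A\|_2\|B\|_2$.

**(F2) Gaussian hypercontractivity** [Ja, Chapter 5]. If $u$ is a real polynomial of degree at most $D$ and $q\ge2$, then $\|u\|_{L^q}\le(q-1)^{D/2}\|u\|_{L^2}$.

**(F3) The Bernstein–Zygmund inequality** [Zy, Chapter X]. If $\tau$ is a trigonometric polynomial of degree at most $m$ and $p\ge1$, then $\int_0^{2\pi}|\tau'|^p\le m^p\int_0^{2\pi}|\tau|^p$.

**(F4) Chebyshev's extremal inequality** [Ri, Chapter 2]. A real polynomial $q$ of degree at most $k$ satisfies
$$|q(3)|\le(3+\sqrt8)^k\max_{[-1,1]}|q|\le 6^k\max_{[-1,1]}|q|.$$
Applying a norming functional gives the same bound for polynomials with values in a real normed space.

## 3. Reduction to the set algebra

Let $E$ be a finite set and let $\ell\ge0$. Consider multilinear polynomials
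$$F=\sum_{S\subseteq E}A_Sx^S,\qquad A_S\in\mathcal M_\ell,\qquad x^S=\prod_{i\in S}x_i,$$
in variables that commute with each other and with the coefficients. The *set product* $F*G$ is the ordinary product with every monomial divisible by some $x_i^2$ discarded. Any substitution $x_i\mapsto\lambda_ix_i$ with real $\lambda_i$ is a homomorphism for this product. This includes setting variables to zero.

Put $\mathcal H(F)=\{S:A_S\ne0\}$. A *transversal* of $\mathcal H(F)$ is a set that meets each of its members.

For $1\le m\le d$, say that $F$ has *type $(m,d)$* if all members of $\mathcal H(F)$ have size $m$ and every $A_S$ is Hermitian of degree at most $d-m$.

**Theorem 3.** If $F$ has type $(m,d)$ and $F*F=0$, then $\mathcal H(F)$ has a transversal of size at most $2^{17md}$.

The bound does not depend on $E$ or $\ell$. The restriction on the degrees of the coefficients is necessary: $F=\sum_iA_ix_i$ satisfies $F*F=0$ whenever the $A_i$ pairwise anticommute.

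We prove Theorem 3 in Section 4. First we deduce the main results from it.

**Lemma 4.** If $F$ has type $(m,d)$ and $F^{*s}=0$, where $s\ge2$, then $\mathcal H(F)$ has a transversal of size at most $2^{17(s-1)^2md+1}$.

*Proof.* If $G=\sum B_Sx^S$ has type $(m,d)$, then $G^{*b}$ has type $(bm,bd)$. Indeed, its coefficients are sums of products $B_{S_1}\cdots B_{S_b}$, and each sum is invariant under reversing the order of the factors.

Let $e\ge1$ be least with $2^e\ge s$. Then $F^{*2^e}=0$ and $2^{e-1}\le s-1$.

Suppose that $G$ has type $(m,d)$ and $G^{*2^{j+1}}=0$. By Theorem 3, $\mathcal H(G^{*2^j})$ has a transversal of size at most $2^{17\cdot4^jmd}$. Setting those variables to zero turns $G$ into a polynomial $G'$ of type $(m,d)$ with $(G')^{*2^j}=0$.

Start from $F$ and do this for $j=e-1,\dots,0$. The final polynomial is zero, so the deleted variables form a transversal of $\mathcal H(F)$. Their number is at most
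$$\sum_{j<e}2^{17\cdot4^jmd}\le2^{17(s-1)^2md+1}.\qquad\blacksquare$$

Now fix a set $T$ of qubits. Write each operator as $A=\sum_QA_Q\otimes Q$, where $Q$ runs over the Pauli strings on $T$ and $A_Q$ acts on the other qubits.

Fix real numbers $t_{i,\sigma}$ for $i\in T$ and $\sigma\in\{X,Y,Z\}$, and put $t^Q=\prod_{i\in\operatorname{supp}Q}t_{i,Q_i}$. On the operators with $\deg_TA\le a$, define the linear map
$$L_a(A)=\sum_{|Q|=a}t^QA_Q\,x^{\operatorname{supp}Q}.$$

**Lemma 5.** If $\deg_TA\le a$ and $\deg_TB\le b$, then $\deg_T(AB)\le a+b$ and
$$L_{a+b}(AB)=L_a(A)*L_b(B).$$

*Proof.* We have $AB=\sum_{Q,Q'}A_QB_{Q'}\otimes QQ'$. The product $QQ'$ is a scalar multiple of a Pauli string supported in $\operatorname{supp}Q\cup\operatorname{supp}Q'$. That string has support of size $a+b$ exactly when $|Q|=a$, $|Q'|=b$, and the two supports are disjoint. In that case the scalar is $1$ and $t^{QQ'}=t^Qt^{Q'}$. $\blacksquare$

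*Proof of Theorem 2.* (a) If $\deg_TA=0$, there is nothing to prove. Otherwise put $a=\deg_TA\ge1$ and $F=L_a(A)$.

The Pauli coefficients of $A$ are real, so $F$ has type $(a,d)$. The coefficient of $x^S$ in $F$, for $|S|=a$, is $\sum_{\operatorname{supp}Q=S}t^QA_Q$. Distinct strings $Q$ give distinct monomials $t^Q$. We can therefore choose $t$, outside the zero sets of finitely many nonzero polynomials, so that
$$\mathcal H(F)=\{\operatorname{supp}Q:|Q|=a,\ A_Q\ne0\}.\tag{1}$$

Since $A$ is Hermitian with at most $s$ distinct eigenvalues, $A^s$ is a linear combination of $I,A,\dots,A^{s-1}$. Hence $\deg_T(A^s)<sa$, and Lemma 5 gives
$$F^{*s}=L_{sa}(A^s)=0.$$
By Lemma 4, $\mathcal H(F)$ has a transversal $D\subseteq T$ with $|D|\le2^{17(s-1)^2ad+1}$. By (1), $\deg_{T\setminus D}A\le a-1$.

Repeat the argument with $T\setminus D$ in place of $T$, keeping the same operator $A$. The process stops when $A$ acts trivially on the remaining set. Thus
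$$|T\cap\operatorname{supp}A|\le\sum_{a=1}^m2^{17(s-1)^2ad+1}\le2^{17(s-1)^2md+2}\le2^{19(s-1)^2md}.$$

(b) Add one qubit outside $T$ and put
$$H=\begin{pmatrix}0&A\\A^*&0\end{pmatrix}=\sum_P\big(\operatorname{Re}\widehat A(P)\,X-\operatorname{Im}\widehat A(P)\,Y\big)\otimes P.$$
Then $H$ is Hermitian and $H^2=I$. It has degree at most $d+1$ and satisfies $\deg_TH\le m$. Also $T\cap\operatorname{supp}H=T\cap\operatorname{supp}A$. Apply (a) with $s=2$. $\blacksquare$

*Proof of Theorem 1.* Apply Theorem 2(b) with $m=d$ and $T$ the set of all qubits. This gives the first bound, which is at most $K=2^{38d^2}$. So $U$ has at most $(3K+1)^d\le2^{40d^3}$ terms. Since $\sum_P|\widehat U(P)|^2=1$, the second bound follows from the Cauchy–Schwarz inequality. $\blacksquare$

## 4. Proof of Theorem 3

Throughout this section $F=\sum_SA_Sx^S$ has type $(m,d)$, and $k=d-m$. Products written without $*$ are ordinary products. For $R\subseteq E$ put $\partial_R=\prod_{i\in R}\partial/\partial x_i$.

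Let $g,h$ be independent standard Gaussian vectors in $\mathbb R^E$. Define the *Wick square* of $F$ by
$$W(g)=\mathbb E_h\big[F(g+\mathrm ih)^2\big].$$
By multilinearity, $F(g+\mathrm ih)=\sum_R\mathrm i^{|R|}h^R\,\partial_RF(g)$. The monomials $h^R$ are orthonormal, so
$$W(g)=\sum_{R\subseteq E}(-1)^{|R|}\big(\partial_RF(g)\big)^2.\tag{2}$$

We show that $W$ is small when $F*F=0$ and the weight of $F$ is spread over many variables. We then show that $W$ is never too small.

### 4.1 An upper bound for the Wick square

Put $w_i=\sum_{S\ni i}\|A_S\|_2^2$.

**Lemma 6.** If $F*F=0$, then $\mathbb E\|W(g)\|_2^2\le4^m9^k\sum_iw_i^2$.

*Proof.* Write $F(x)^2=\sum_\alpha C_\alpha x^\alpha$, where $\alpha\in\{0,1,2\}^E$ and
$$C_\alpha=\sum_{1_S+1_{S'}=\alpha}A_SA_{S'}.$$
For $a=0,1,2$, the expectation $\mathbb E_h(g_i+\mathrm ih_i)^a$ equals $1$, $g_i$ and $g_i^2-1$ respectively. These functions are orthogonal, with squared norms $1,1,2$. Let $j(\alpha)$ be the number of entries of $\alpha$ equal to $2$. Then
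$$\mathbb E\|W(g)\|_2^2=\sum_\alpha2^{j(\alpha)}\|C_\alpha\|_2^2.$$

If $j(\alpha)=0$, then $C_\alpha$ is a coefficient of $F*F$, so it vanishes. In general, the sum defining $C_\alpha$ has at most $4^{m-j(\alpha)}$ terms. Cauchy–Schwarz and (F1) now give
$$\mathbb E\|W(g)\|_2^2\le4^m\sum_{S\cap S'\ne\emptyset}\|A_SA_{S'}\|_2^2\le4^m9^k\sum_{S\cap S'\ne\emptyset}\|A_S\|_2^2\|A_{S'}\|_2^2\le4^m9^k\sum_iw_i^2.\qquad\blacksquare$$

### 4.2 A lower bound for the Wick square

In a sufficiently high moment, the term $R=\emptyset$ of (2) dominates all the others. We first prove a scalar form of this statement.

**Lemma 7.** Let $u$ be a real multilinear polynomial, homogeneous of degree $m\ge1$. For every even integer $p\ge2$,
$$\Big\|\sum_{R\ne\emptyset}(\partial_Ru)^2\Big\|_{L^{p/2}}\le\frac{12^m}{p}\,\|u\|_{L^p}^2.$$

*Proof.* Let $\gamma_p$ be the $L^p$ norm of a standard Gaussian variable. Since $\gamma_p^p=(p-1)!!\ge(p/2)!$, we have $\gamma_p^2\ge p/(2e)\ge p/6$.

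Let $v$ be any real polynomial of degree at most $m$, and let $h,h'$ be independent standard Gaussian vectors. Then
$$\tau(\theta)=v(h\cos\theta+h'\sin\theta)$$
is a trigonometric polynomial of degree at most $m$. For each $\theta$, the vectors $h\cos\theta+h'\sin\theta$ and $-h\sin\theta+h'\cos\theta$ are independent standard Gaussian vectors. Therefore
$$\mathbb E|\tau(\theta)|^p=\mathbb E|v(h)|^p,\qquad \mathbb E|\tau'(\theta)|^p=\gamma_p^p\,\mathbb E|\nabla v(h)|^p.$$
Taking expectations in (F3) gives
$$\mathbb E|\nabla v(h)|^p\le(m/\gamma_p)^p\,\mathbb E|v(h)|^p.\tag{3}$$

Now fix $g$ and take $v(h)=u(g+h)=\sum_Rh^R\,\partial_Ru(g)$. Put $V(g)=\sum_{R\ne\emptyset}(\partial_Ru(g))^2$. Then
$$V(g)\le\sum_R|R|\,(\partial_Ru(g))^2=\mathbb E_h|\nabla v(h)|^2.$$
By Jensen's inequality and (3),
$$V(g)^{p/2}\le(m/\gamma_p)^p\,\mathbb E_h|u(g+h)|^p.$$

Average over $g$. The vector $g+h$ has the law of $\sqrt2\,g$ and $u$ is homogeneous, so
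$$\|V\|_{L^{p/2}}\le\frac{m^22^m}{\gamma_p^2}\|u\|_{L^p}^2\le\frac{6m^22^m}{p}\|u\|_{L^p}^2.$$
Finally, $m^2\le4^{m-1}$ gives $6m^22^m\le12^m$. $\blacksquare$

The next lemma does not assume $F*F=0$.

**Lemma 8.** If $\sum_S\|A_S\|_2^2=1$, then $\mathbb E\|W(g)\|_2^2\ge\frac14\,9^{-k}\,36^{-2md}$.

*Proof.* **Step 1: product states.** Let $\omega=(\omega_1,\dots,\omega_\ell)$ be uniform on $\{\pm e_X,\pm e_Y,\pm e_Z\}^\ell$, where $e_X,e_Y,e_Z$ is the standard basis of $\mathbb R^3$. For a Pauli string $P$ put $\omega^P=\prod_{j\in\operatorname{supp}P}\omega_{j,P_j}$. Then
$$\mathbb E_\omega[\omega^P\omega^{P'}]=3^{-|P|}\,\mathbf 1_{P=P'}.\tag{4}$$

Define the positive semidefinite operator
$$M_\omega=\bigotimes_{j=1}^\ell\big(I+\omega_{j,X}X+\omega_{j,Y}Y+\omega_{j,Z}Z\big)=\sum_P\omega^PP.$$
For Hermitian $B\in\mathcal M_\ell$ put
$$\langle B\rangle_\omega=2^{-\ell}\operatorname{Tr}(M_\omega B)=\sum_P\widehat B(P)\omega^P,\qquad B^\sharp(\omega)=\sum_P3^{|P|}\widehat B(P)\omega^P.$$
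Both quantities are real, and $\langle\cdot\rangle_\omega$ is a state.

By (4), $\mathbb E_\omega M_\omega=I$ and $\mathbb E_\omega[B^\sharp(\omega)M_\omega]=B$. Hence
$$0\preceq\mathbb E_\omega\big[(B^\sharp(\omega)I-B)\,M_\omega\,(B^\sharp(\omega)I-B)\big]=\mathbb E_\omega\big[B^\sharp(\omega)^2M_\omega\big]-B^2.$$
Put $\kappa(\omega,\omega')=\langle M_{\omega'}\rangle_\omega$. This kernel is nonnegative, and $\mathbb E_\omega\kappa(\omega,\omega')=1$ for each $\omega'$. The last display, together with Cauchy–Schwarz for states, gives
$$\langle B\rangle_\omega^2\le\langle B^2\rangle_\omega\le\mathbb E_{\omega'}\big[\kappa(\omega,\omega')B^\sharp(\omega')^2\big].\tag{5}$$

**Step 2: a mixed norm.** Let $p=2\cdot36^d$. For real functions $\phi(\omega,g)$ that are polynomial in $g$, define the norm
$$N(\phi)=\big(\mathbb E_\omega\|\phi(\omega,\cdot)\|_{L^p}^2\big)^{1/2}.$$
For real $z$ put
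$$f_z(\omega,g)=\sum_S\sum_Pz^{|P|}\,\widehat{A_S}(P)\,\omega^Pg^S.$$
Thus $f_1=\langle F(g)\rangle_\omega$ and $f_3=F(g)^\sharp(\omega)$. By (4) and the normalisation of $F$,
$$N(f_1)^2\ge\mathbb E_{\omega,g}f_1^2\ge3^{-k}.\tag{6}$$

For $z\in[-1,1]$, let $\eta_1,\dots,\eta_\ell$ be independent signs with mean $z$. Then
$$f_z(\omega,g)=\mathbb E_\eta f_1\big((\eta_j\omega_j)_j,\,g\big).$$
Sign changes preserve the law of $\omega$, so $N(f_z)\le N(f_1)$ for these $z$. The map $z\mapsto f_z$ is a polynomial of degree at most $k$. By (F4),
$$N(f_3)\le6^kN(f_1).\tag{7}$$

**Step 3: absorbing the derivative terms.** Put $V(\omega,g)=\sum_{R\ne\emptyset}(\partial_Rf_3(\omega,g))^2$, where the derivatives are taken in $g$. Each $f_3(\omega,\cdot)$ is real, multilinear and homogeneous of degree $m$. Lemma 7 and (7) give
$$\mathbb E_\omega\|V(\omega,\cdot)\|_{L^{p/2}}\le\frac{12^m36^k}{p}N(f_1)^2\le\frac12N(f_1)^2.\tag{8}$$

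Every $\partial_RF(g)$ is Hermitian, so (2) implies
$$F(g)^2\preceq W(g)+\sum_{R\ne\emptyset}(\partial_RF(g))^2.$$
Apply $\langle\cdot\rangle_\omega$. Use the left inequality of (5) for $F(g)$ and the right inequality for each $\partial_RF(g)$. This gives
$$f_1(\omega,g)^2\le\big|\langle W(g)\rangle_\omega\big|+\mathbb E_{\omega'}\big[\kappa(\omega,\omega')V(\omega',g)\big].$$

Take $L^{p/2}$ norms in $g$, apply Minkowski's inequality, and average over $\omega$. Since $\mathbb E_\omega\kappa(\omega,\omega')=1$, inequality (8) yields
$$N(f_1)^2\le\mathbb E_\omega\big\|\langle W\rangle_\omega\big\|_{L^{p/2}}+\frac12N(f_1)^2.\tag{9}$$

**Step 4: returning to the second moment.** For each $\omega$, the function $g\mapsto\langle W(g)\rangle_\omega$ is a real polynomial of degree at most $2m$. By (F2), Cauchy–Schwarz and (4),
$$\mathbb E_\omega\big\|\langle W\rangle_\omega\big\|_{L^{p/2}}\le(p/2)^m\big(\mathbb E_{\omega,g}\langle W(g)\rangle_\omega^2\big)^{1/2}\le36^{md}\big(\mathbb E\|W(g)\|_2^2\big)^{1/2}.$$
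By (9) and (6), the left side is at least $\frac12 3^{-k}$. Squaring proves the lemma. $\blacksquare$

### 4.3 Rescaling, and the end of the proof

Suppose that $F*F=0$ and $F\ne0$. Let $S_1,\dots,S_r$ be a maximal family of pairwise disjoint members of $\mathcal H(F)$. Their union is a transversal of size $mr$, so it suffices to bound $mr$.

Set all variables outside this union to zero. This preserves the type of $F$ and the equation $F*F=0$. We may therefore assume that $S_1,\dots,S_r$ partition $E$.

For $y\in\mathbb R^E$ write $y(S)=\sum_{i\in S}y_i$, and define
$$\mathcal Z(y)=\sum_S\|A_S\|_2^2\,e^{y(S)},\qquad\varphi(y)=\log\mathcal Z(y)-\frac{y(E)}r.$$
Some $j$ satisfies $y(S_j)\ge y(E)/r$. Hence $\varphi(y)\ge\min_j\log\|A_{S_j}\|_2^2$ for all $y$.

It follows that $\varphi(y)+\frac1r\sqrt{1+|y|^2}$ attains its minimum. At a minimiser $y$ we have $|\partial_i\varphi(y)|\le1/r$ for every $i$. Computing this derivative gives
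$$\frac1{\mathcal Z(y)}\sum_{S\ni i}\|A_S\|_2^2\,e^{y(S)}\le\frac2r\qquad\text{for all }i\in E.$$

Substitute $x_i\mapsto e^{y_i/2}x_i$ in $F$ and divide by $\sqrt{\mathcal Z(y)}$. The new polynomial, still called $F$, has type $(m,d)$ and satisfies
$$F*F=0,\qquad\sum_S\|A_S\|_2^2=1,\qquad\sum_iw_i=m,\qquad\max_iw_i\le\frac2r.$$
Lemmas 8 and 6 now give
$$\frac14\,9^{-k}\,36^{-2md}\le\mathbb E\|W(g)\|_2^2\le4^m9^k\,\frac{2m}r.$$
Since $8m^24^m\le81^m$ and $m+k=d$,
$$mr\le8m^24^m\,81^k\,1296^{md}\le81^d\,1296^{md}\le104976^{md}<2^{17md}.$$
This proves Theorem 3, and with it Theorems 1 and 2. $\blacksquare$

## 5. The conjectured rate for block-multilinear unitaries

Call an operator *$d$-block-multilinear* if its qubits can be partitioned into $d$ blocks so that every term acts on at most one qubit of each block. Such an operator has degree at most $d$.

**Corollary 9.** A $d$-block-multilinear unitary $U$ satisfies
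$$|\operatorname{supp}U|\le d\,2^{19(d+1)}\qquad\text{and}\qquad\sum_P|\widehat U(P)|\le2^{O(d^2)}.$$
Both bounds are optimal up to the constants in the exponents.

*Proof.* Apply Theorem 2(b) with $m=1$ to each block. Then count terms as in the proof of Theorem 1.

For the first lower bound we use the ternary tree of [JKMN]. Put $H_1=Z$. Given copies $H',H'',H'''$ of $H_{d-1}$ on disjoint sets of qubits, add one new qubit and put
$$H_d=\tfrac1{\sqrt3}\big(X\otimes H'+Y\otimes H''+Z\otimes H'''\big).$$
The three summands in parentheses anticommute and each squares to $I$, so $H_d$ is a quantum Boolean function. It acts on $(3^d-1)/2$ qubits, and the levels of the tree serve as blocks.

For the second lower bound, the quantum Boolean function $O_d$ described in [SVZ, §4] is $d$-block-multilinear and has $2^{\Omega(d^2)}$ nonzero Pauli coefficients of equal modulus. Its $\ell_1$ norm is therefore $2^{\Omega(d^2)}$. $\blacksquare$

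The same argument gives the conjectured bound $2^{O(d)}$ for a degree-$d$ unitary whenever its qubits can be split into $2^{O(d)}$ blocks, with each term acting on $O(1)$ qubits of each block.

For arbitrary unitaries of degree $d$, the largest possible support now lies between $(3^d-1)/2$ and $2^{19d(d+1)}$. The only loss in the proof that exceeds $2^{O(d)}$ is the factor $(p/2)^m$ in Step 4 of Lemma 8.
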